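\documentclass[12pt]{amsart}
\usepackage{amssymb, enumerate}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Cred}{C^*_{\mathrm{red}}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Ed}{\mathcal{E}}
\newcommand{\cb}{\mathrm{cb}}

\title[Exactness and local lifting property]
{Exactness of discrete groups and embeddings into C$^*$-algebras with the local lifting property}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a countable group is exact if and only if its reduced C$^*$-algebra embeds into a C$^*$-algebra with the local lifting property.
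For a finitely generated non-exact group, the completely bounded distance from the span of a ball to the subspaces of $C^*(F_\infty)$ grows exponentially with the radius.
This holds in every C$^*$-completion between the full one and the reduced one.
As a consequence, there is a hyperbolic group whose full C$^*$-algebra embeds into no C$^*$-algebra with the local lifting property.
The proof compares two matrix models of one trace, which come from signed graphs of large girth inside the group.
\end{abstract}

\maketitle

\section{Introduction}

A discrete group is exact if its reduced C$^*$-algebra is exact.
For finitely generated groups, this is equivalent to property A of the Cayley graph (Guentner--Kaminker \cite{GK}, Ozawa \cite{Ozawa}).
Hyperbolic groups and amenable groups are exact.
The first non-exact groups were found by Gromov \cite{Gromov}.
Osajda constructed non-exact groups with the Haagerup property \cite{OsajdaLabel} and residually finite ones \cite{OsajdaRF}.

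The local lifting property (LLP) of Kirchberg \cite{KirchbergLLP} is another weakening of nuclearity.
Its basic example is the full C$^*$-algebra $C^*(F_\infty)$ of the free group, which is not exact.
Thom \cite{ThomF} and Ioana, Spaas, and Wiersma \cite{ISW} used property (T) and its relative version to give groups whose full C$^*$-algebras do not have the LLP.

The LLP does not pass to subalgebras.
Its hereditary counterpart was studied by Junge and Pisier \cite[Section 4]{JP}.
For a finite dimensional operator space $E$, they considered the completely bounded distance $d_f(E)$ from $E$ to the subspaces of $C^*(F_\infty)$.
For a C$^*$-algebra $A$, let $d_f(A)$ be the supremum of $d_f(E)$ over the finite dimensional subspaces $E \subseteq A$.
We say that $A$ is locally embeddable into $C^*(F_\infty)$ if $d_f(A) = 1$.
Exact C$^*$-algebras have this property, and so do all subalgebras of C$^*$-algebras with the LLP.
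Junge and Pisier proved that some separable C$^*$-algebras do not have it.
Their argument rests on non-separability of the space of $n$-dimensional operator spaces, and it does not decide the case of a prescribed algebra.
To our knowledge, it has been open whether the reduced or the full C$^*$-algebra of a non-exact group can be locally embeddable into $C^*(F_\infty)$.
We show that this never happens.

\begin{theorem}\label{TheoremIntro}
For a countable group $G$, the following conditions are equivalent:
\begin{enumerate}
\item\label{CondExact} The group $G$ is exact,
\item\label{CondEmbed} The algebra $\Cred(G)$ embeds into a C$^*$-algebra with the LLP,
\item\label{CondOne} The algebra $\Cred(G)$ is locally embeddable into $C^*(F_\infty)$,
\item\label{CondFinite} There exists a unitary representation $\pi$ of $G$ which weakly contains the regular representation and satisfies $d_f(C^*_\pi(G)) < \infty$.
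\end{enumerate}
\end{theorem}

Condition (\ref{CondFinite}) covers the full C$^*$-algebra.
It also gives an obstruction for some exact groups.

\begin{corollary}\label{CorollaryIntro}
If $C^*(G)$ embeds into a C$^*$-algebra with the LLP, then $G$ is exact.
The converse fails for some hyperbolic group.
\end{corollary}

Let us compare these statements with earlier results.
Sako \cite{SakoWeak, SakoApprox} proved that local reflexivity, another consequence of exactness, characterizes property A when it is imposed on the uniform Roe algebra.
Zhao and Dong \cite{ZD} showed that it does not characterize exactness when it is imposed on $\Cred(G)$.
Theorem \ref{TheoremIntro} says that local embeddability does.
The closest results are due to Deng and Tian \cite{DT} and to Fu, Li, and Zhang \cite{FLZ}.
They characterize property A by equality of the maximal and the reduced uniform Roe algebras.
Together with Fell's absorption principle, this already implies that $G$ is exact if $C^*(G)$ itself has the LLP.
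That deduction uses the maximal norm on $C^*(G) \otimes \BB(\ell_2)$, so it does not apply to an embedding into a larger algebra, or to $\Cred(G)$.
For our purpose, we need to exceed the minimal norm with the smaller norm inherited from $\BB(\ell_2 G) \otimes_{\max} \BB(\ell_2)$.

In Section \ref{SectionGraph}, we find graphs of large girth and large average degree in a non-exact group, together with signings of small norm.
Section \ref{SectionPreliminary} collects the facts on the LLP and on the constant $d_f$.
In Section \ref{SectionState}, we attach two families of matrices to the graphs, one with signs and one without.
They have the same limit distribution, and this produces a state on a maximal tensor product.
The main theorem is proved in Section \ref{SectionProof}, in a quantitative form.
The last section contains Corollary \ref{CorollaryIntro}, an application to crossed products, and some problems.

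\section{Non-exact group and signed graph}\label{SectionGraph}

\subsection{Graph in a group}
All groups in this paper are countable and discrete.
Graphs have no loops and no multiple edges.
The girth of a graph is the length of its shortest cycle.

\begin{definition}
Let $S$ be a finite symmetric subset of a group $G$ with $1_G \notin S$.
An $S$-graph is a finite graph $\Gamma = (V, \Ed)$ such that $V$ is a non-empty subset of $G$ and that $y x^{-1} \in S$ for every edge $\{x, y\} \in \Ed$.
\end{definition}

If $S$ generates $G$, the $S$-graphs are the non-empty finite subgraphs of the Cayley graph.
For $Y \subseteq V$, denote by $\partial Y$ the set of edges of $\Gamma$ which have exactly one end in $Y$.

Uniform local amenability was introduced by Brodzki, Niblo, \v{S}pakula, Willett, and Wright \cite{BNSWW}.
Elek proved that it implies property A.
We need the following form of his result.

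\begin{theorem}[Theorem 1 of \cite{Elek}]\label{TheoremElek}
Let $X$ be an infinite connected graph of bounded degree without property A.
There exists $h > 0$ with the following property:
for every natural number $K$, there is a non-empty finite subgraph of $X$ in which every non-empty set $Y$ of at most $K$ vertices satisfies $\sharp(\partial Y) > h \, \sharp(Y)$.
\end{theorem}

Elek's statement concerns boundary vertices.
It implies the above one, because a set has at least as many boundary edges as boundary vertices.
As $K \to \infty$, these subgraphs form a sequence of weak expander spaces in the sense of Sako \cite{SakoWeak}.

For the rest of this section, $G$ is a non-exact group generated by a finite symmetric set $S$ with $1_G \notin S$.
Its Cayley graph does not have property A (\cite{GK, Ozawa}, see also \cite[Theorems 5.1.6 and 5.5.7]{BO}).
Fix a constant $h$ given by Theorem \ref{TheoremElek} and define
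\begin{eqnarray*}
D = \sharp(S), \qquad \rho = 1 - \frac{h^2}{4 D^2}.
\end{eqnarray*}
One-point sets show that $h < D$, so $0 < \rho < 1$.
Denote by $S(m)$ the set of elements of $G$ whose word length is between $1$ and $m$.

\subsection{Return probability}
The next lemma is the Cheeger inequality for functions with small support.

\begin{lemma}\label{LemmaWalk}
For every natural number $T$, there exist a non-empty finite set $V \subseteq G$ and a symmetric stochastic matrix $P$ indexed by $V$ which satisfy the following conditions:
\begin{itemize}
\item If $P(x, y) > 0$ and $x \neq y$, then $y x^{-1} \in S$,
\item For $1 \le t \le T$ and $x, y \in V$, we have $P^t(x, y) \le \rho^t$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $(V, \Ed)$ be the $S$-graph given by Theorem \ref{TheoremElek} for $K = (D + 1)^T$.
Let $\Delta$ be its Laplacian, that is,
$\langle \Delta f, f \rangle = \sum_{\{x, y\} \in \Ed} |f(x) - f(y)|^2$.
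The degrees are at most $D$, so $0 \le \Delta \le 2D$.
Define $P = 1 - \Delta / (2D)$.
This is a symmetric stochastic matrix and a positive operator.
It satisfies the first condition.

Let $f$ be a real function on $V$ which is supported on at most $K$ points.
Every level set $\{f^2 > u\}$, $u > 0$, has at most $K$ points.
Integrating the isoperimetric inequality over $u$ and using the Cauchy--Schwarz inequality, we get
\begin{eqnarray*}
h \|f\|^2
\le \sum_{\{x, y\} \in \Ed} |f(x)^2 - f(y)^2|
\le \langle \Delta f, f \rangle^{1/2} \, (2D)^{1/2} \|f\|.
\end{eqnarray*}
Hence $\langle P f, f \rangle \le \rho \|f\|^2$.

Fix $y \in V$.
The ball of radius $T$ around $y$ in the graph $(V, \Ed)$ has at most $K$ points.
Let $Q$ be the orthogonal projection onto the functions supported on this ball.
We have shown that $0 \le QPQ \le \rho$.
A walk of length $t \le T$ starting at $y$ stays in the ball.
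Therefore $P^t(x, y) = \langle (QPQ)^t \delta_y, \delta_x \rangle \le \rho^t$.
\end{proof}

\subsection{Random graph of large girth}
We sample edges from a power of $P$ and apply the deletion method of Erd\H{o}s \cite{Erdos}.
Sampling from a power of a Markov operator also appears in Thom \cite{ThomSpectral}.
Random graphs and signings in spaces without property A are used in \cite{FLZ}.

\begin{lemma}\label{LemmaGirth}
Let $m$ be a natural number such that $d = 1 / (2 \rho^m)$ is at least $2$.
For every natural number $r \ge 3$, there exists a bipartite $S(m)$-graph $(V, \Ed)$ such that
\begin{enumerate}
\item The girth is greater than $r$,
\item Every vertex has degree at most $16 d$,
\item The average degree $2 \, \sharp(\Ed) / \sharp(V)$ is at least $d / 4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $V$ and $P$ from Lemma \ref{LemmaWalk} for $T = mr$, and put $R = P^m$.
Note that $d R(x, y) \le d \rho^m = 1/2$.
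For each pair of distinct points $x, y \in V$, draw the edge $\{x, y\}$ with probability $d R(x, y)$, independently of the other pairs.
The result is almost surely an $S(m)$-graph.
We estimate three random variables.

Let $Z_1$ be the number of edges.
The expected degree of $x$ is $d (1 - R(x, x))$.
It lies between $3d/4$ and $d$, because $R(x, x) \le \rho^m \le 1/4$.
Hence the expectation of $Z_1$ is at least $(3d / 8) \, \sharp(V)$.

Let $Z_2$ be the number of edges which meet a vertex of degree greater than $16 d$.
We have $Z_2 \le \sum_x \deg(x)^2 / (16 d)$.
Since $\deg(x)$ is a sum of independent Bernoulli variables, its second moment is at most $d^2 + d \le 3 d^2 / 2$.
Hence the expectation of $Z_2$ is at most $(3d / 32) \, \sharp(V)$.

Let $Z_3$ be the number of cycles of length at most $r$.
A cycle of length $l$ corresponds to $2l$ sequences of vertices, and its $l$ edges are drawn independently.
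By Lemma \ref{LemmaWalk}, the expectation of $Z_3$ is at most
\begin{eqnarray*}
\sum_{l = 3}^r \frac{d^l}{2l} \sum_{x \in V} R^l(x, x)
\le \frac{\sharp(V)}{6} \sum_{l = 3}^r (d \rho^m)^l
\le \frac{\sharp(V)}{24}
\le \frac{d}{48} \, \sharp(V).
\end{eqnarray*}

Since $3/8 - 3/32 - 1/48 > 1/4$, some outcome is an $S(m)$-graph satisfying $Z_1 - Z_2 - Z_3 \ge (d/4) \, \sharp(V)$.
Delete the edges counted by $Z_2$, and delete one edge from each remaining cycle of length at most $r$.
At least $(d/4) \, \sharp(V)$ edges are left, and the first two conditions hold.
Every graph has a spanning bipartite subgraph which contains at least half of the edges.
Such a subgraph satisfies all three conditions.
\end{proof}

\subsection{Signing}
A signing of a graph $(V, \Ed)$ is a map $\chi \colon \Ed \to \{1, -1\}$.
The signed adjacency operator $A_\chi$ on $\ell_2 V$ has the matrix coefficient $\chi(\{x, y\})$ at $(x, y)$ if $\{x, y\} \in \Ed$, and $0$ otherwise.

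\begin{theorem}[Marcus, Spielman, and Srivastava \cite{MSS}]\label{TheoremMSS}
A finite bipartite graph whose degrees are at most $k$, $k \ge 2$, has a signing $\chi$ with $\|A_\chi\| \le 2 \sqrt{k - 1}$.
\end{theorem}

More precisely, they give a signing for which the largest eigenvalue is bounded by the spectral radius of the universal covering tree.
For a bipartite graph, the spectrum of $A_\chi$ is symmetric, and we get the norm estimate.
Applying it to the graphs of Lemma \ref{LemmaGirth}, we obtain the conclusion of this section.

\begin{proposition}\label{PropositionGraphs}
Suppose that $d = 1 / (2 \rho^m) \ge 2$.
There exist $S(m)$-graphs $(V_n, \Ed_n)$ and signings $\chi_n$, $n \in \mathbb{N}$, such that the girth tends to infinity and that
\begin{eqnarray*}
\frac{2 \, \sharp(\Ed_n)}{\sharp(V_n)} \ge \frac{d}{4}, \qquad \|A_{\chi_n}\| \le 8 \sqrt{d}.
\end{eqnarray*}
\end{proposition}

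\section{Preliminary on operator algebra}\label{SectionPreliminary}

\subsection{Local lifting property}
We abbreviate `unital completely positive' to u.c.p.
The algebraic tensor product is written as $\otimes$.

\begin{definition}[Kirchberg \cite{KirchbergLLP}]
A unital C$^*$-algebra $A$ has the LLP if the following holds for every unital C$^*$-algebra $C$, every closed ideal $J \subseteq C$, and every u.c.p.\ map $\Psi \colon A \to C / J$:
the restriction of $\Psi$ to any finite dimensional operator system lifts to a u.c.p.\ map into $C$.
A non-unital C$^*$-algebra has the LLP if its unitization does.
\end{definition}

\begin{theorem}[Kirchberg \cite{KirchbergLLP, KirchbergUHF}]\label{TheoremKirchberg}
A C$^*$-algebra $A$ has the LLP if and only if the minimal and the maximal norms agree on $A \otimes \BB(\ell_2)$.
The algebra $C^*(F_\infty)$ has the LLP.
\end{theorem}

In particular, nuclear C$^*$-algebras have the LLP.
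Proofs can be found in \cite[Chapter 13]{BO}.
We repeatedly use the fact that the tensor product of two contractive completely positive maps is contractive and completely positive for the maximal norms \cite[Theorem 3.5.3]{BO}.

\subsection{Local embeddability}

\begin{definition}[Section 4 of \cite{JP}]
For a non-zero finite dimensional operator space $E$, define
\begin{eqnarray*}
d_f(E) = \inf \left\{ \|i\|_{\cb} \, \|i^{-1}\|_{\cb} \right\},
\end{eqnarray*}
where $i$ runs over the linear isomorphisms from $E$ onto subspaces of $C^*(F_\infty)$.
\end{definition}

The next two lemmas go back to \cite{JP}.
We include their short proofs.

\begin{lemma}\label{LemmaSubalgebra}
If a non-zero C$^*$-algebra $A_0$ embeds into a C$^*$-algebra $A$ with the LLP, then $d_f(A_0) = 1$.
\end{lemma}

\begin{proof}
We may assume that $A$ is unital.
Write $A$ as a quotient of $C^*(F)$ for a free group $F$.
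A finite dimensional subspace of $A_0$ is contained in a finite dimensional operator system $E \subseteq A$.
By the LLP, the inclusion of $E$ has a u.c.p.\ lift $i \colon E \to C^*(F)$.
The quotient map is a completely contractive left inverse of $i$, so $i$ is completely isometric.
The space $i(E)$ lies in the full C$^*$-algebra of a countable subgroup of $F$, which embeds into $C^*(F_\infty)$.
\end{proof}

\begin{lemma}\label{LemmaTensor}
Let $B$ be a countable product of matrix algebras and let $E \subseteq \BB(\HH)$ be a non-zero finite dimensional subspace.
Every $z \in E \otimes B$ satisfies
\begin{eqnarray*}
\|z\|_{\BB(\HH) \otimes_{\max} B} \le d_f(E) \, \|z\|_{\min}.
\end{eqnarray*}
\end{lemma}

\begin{proof}
The algebra $B$ is the range of a conditional expectation on $\BB(\ell_2)$.
By Theorem \ref{TheoremKirchberg}, the minimal and the maximal norms agree on $C^*(F_\infty) \otimes B$.
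Take an injective linear map $i \colon E \to C^*(F_\infty)$ and put $y = (i \otimes \mathrm{id})(z)$.
We have
\begin{eqnarray*}
\|y\|_{\max} = \|y\|_{\min} \le \|i\|_{\cb} \, \|z\|_{\min}.
\end{eqnarray*}

By the factorization theorem for completely bounded maps \cite[Theorem B.7]{BO}, there exist a representation $\sigma$ of $C^*(F_\infty)$ on a Hilbert space $\KK$ and operators $W_1, W_2 \colon \HH \to \KK$ such that
\begin{eqnarray*}
\|W_1\| \, \|W_2\| \le \|i^{-1}\|_{\cb}, \qquad a = W_1^* \sigma(i(a)) W_2, \quad a \in E.
\end{eqnarray*}
Regard all these operators as elements of $\BB(\HH \oplus \KK)$.
Then
\begin{eqnarray*}
z = (W_1^* \otimes 1) \, (\sigma \otimes \mathrm{id})(y) \, (W_2 \otimes 1).
\end{eqnarray*}
Hence the norm of $z$ in $\BB(\HH \oplus \KK) \otimes_{\max} B$ is at most $\|i^{-1}\|_{\cb} \|y\|_{\max}$.
Compressing the first factor to $\HH$, we get the same bound in $\BB(\HH) \otimes_{\max} B$.
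It remains to take the infimum over $i$.
\end{proof}

\subsection{Tracial von Neumann algebra}\label{SubsectionTrace}
Let $M$ be a von Neumann algebra with a faithful normal tracial state $\tau$.
We use two standard facts.
\begin{itemize}
\item
For every unital von Neumann subalgebra $N \subseteq M$, there is a $\tau$-preserving conditional expectation $E_N \colon M \to N$ (\cite[Lemma 1.5.11]{BO}).
\item
Suppose that two families $(v_s)$ and $(w_s)$ in $M$ have the same $*$-moments with respect to $\tau$.
Then $v_s \mapsto w_s$ extends to a $\tau$-preserving isomorphism between the unital von Neumann algebras which they generate.
This follows from uniqueness of the GNS representation.
\end{itemize}

\section{Construction of state associated to signing}\label{SectionState}

In this section, $G$ is an arbitrary group and $S \subseteq G \setminus \{1_G\}$ is a non-empty finite symmetric set.
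We fix $S$-graphs $(V_n, \Ed_n)$ whose girth tends to infinity, and signings $\chi_n$.
We also fix a unitary representation $\pi$ of $G$ on $\HH$ which weakly contains the left regular representation $\lambda$.
This means that $\pi(g) \mapsto \lambda(g)$ extends to a $*$-homomorphism from the C$^*$-algebra $C^*_\pi(G)$ generated by $\pi(G)$ onto $\Cred(G)$.

Junge and Pisier \cite{JP} separated the minimal and the maximal norms on $\BB(\ell_2) \otimes \BB(\ell_2)$ by means of matrix tuples which converge in distribution and are far from each other in the minimal norm.
We follow this scheme.
The point here is that one of the two tuples can be replaced with the group elements themselves.

\subsection{Two matrix models}
Define $B = \prod_n \BB(\ell_2 V_n)$.
For $s \in S$, define partial isometries $v_s^{(n)}$ and $w_s^{(n)}$ on $\ell_2 V_n$ as follows.
If $\{x, sx\} \in \Ed_n$, put
\begin{eqnarray*}
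v_s^{(n)} \delta_x = \delta_{sx}, \qquad w_s^{(n)} \delta_x = \chi_n(\{x, sx\}) \, \delta_{sx}.
\end{eqnarray*}
Otherwise, both operators map $\delta_x$ to $0$.
We obtain elements $v_s = (v_s^{(n)})_n$ and $w_s = (w_s^{(n)})_n$ of $B$.
They have real matrix coefficients and satisfy
\begin{eqnarray*}
v_s^* = v_{s^{-1}}, \qquad w_s^* = w_{s^{-1}}, \qquad \sum_{s \in S} w_s^{(n)} = A_{\chi_n}.
\end{eqnarray*}

Fix a free ultrafilter $\omega$ on $\mathbb{N}$.
Define a tracial state $\tau$ on $B$ by $\tau((b_n)_n) = \lim_\omega \mathrm{tr}(b_n)$, where $\mathrm{tr}$ is the normalized trace.
Limit traces of this kind on weak expander spaces were used in \cite{SakoWeak}.
Let $M$ be the von Neumann algebra generated by the GNS representation of $(B, \tau)$.
The state $\tau$ induces a faithful normal tracial state on $M$, which we also denote by $\tau$.
We write $[b]$ for the image of $b \in B$ in $M$.
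Let $N$ be the unital von Neumann subalgebra of $M$ generated by $\{[v_s] \ |\ s \in S\}$.

\begin{lemma}\label{LemmaMoments}
There exists a $\tau$-preserving unital $*$-homomorphism $\alpha \colon N \to M$ such that $\alpha([v_s]) = [w_s]$ for every $s \in S$.
\end{lemma}

\begin{proof}
Both families are closed under the involution, in the same way.
By Subsection \ref{SubsectionTrace}, it is enough to prove that
\begin{eqnarray*}
\tau(v_{s_l} \cdots v_{s_1}) = \tau(w_{s_l} \cdots w_{s_1}), \qquad s_1, \ldots, s_l \in S.
\end{eqnarray*}
Take $n$ so large that the girth of $(V_n, \Ed_n)$ is greater than $l$, and take $x \in V_n$.
We compare the diagonal coefficients of the two products at $x$.
Both vanish unless
\begin{eqnarray*}
x, \quad s_1 x, \quad s_2 s_1 x, \quad \ldots, \quad s_l \cdots s_1 x
\end{eqnarray*}
is a closed walk in the graph.
For a closed walk, the first coefficient is $1$ and the second one is the product of the signs along the walk.
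The walk uses at most $l$ edges, so these edges form a tree.
A closed walk in a tree passes through every edge an even number of times.
Thus the product of the signs is $1$.
\end{proof}

\subsection{Minimal norm}
Define an element $z$ of $\BB(\HH) \otimes B$ by
\begin{eqnarray*}
z = \sum_{s \in S} \pi(s) \otimes w_s.
\end{eqnarray*}
The following is a form of Fell's absorption principle.
It depends on the fact that the vertices of our graphs are elements of $G$.

\begin{lemma}\label{LemmaMin}
We have $\|z\|_{\min} = \sup_n \|A_{\chi_n}\|$.
\end{lemma}

\begin{proof}
The minimal norm of $z$ is the supremum of the norms of the operators $z_n = \sum_s \pi(s) \otimes w_s^{(n)}$.
Define a unitary operator $U_n$ on $\HH \otimes \ell_2 V_n$ by
\begin{eqnarray*}
U_n (\xi \otimes \delta_x) = \pi(x) \xi \otimes \delta_x, \qquad \xi \in \HH, \ x \in V_n.
\end{eqnarray*}
The vector $w_s^{(n)} \delta_x$ is either $0$ or $\pm \delta_{sx}$.
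In both cases,
\begin{eqnarray*}
(\pi(s) \otimes w_s^{(n)}) U_n (\xi \otimes \delta_x)
= \pi(sx) \xi \otimes w_s^{(n)} \delta_x
= U_n (\xi \otimes w_s^{(n)} \delta_x).
\end{eqnarray*}
Summing over $s$, we get $U_n^* z_n U_n = 1 \otimes A_{\chi_n}$.
\end{proof}

\subsection{Maximal norm}

\begin{lemma}\label{LemmaMax}
There exists a state $\theta$ on $\BB(\HH) \otimes_{\max} B$ such that
\begin{eqnarray*}
\theta(z) = \lim_\omega \frac{2 \, \sharp(\Ed_n)}{\sharp(V_n)}.
\end{eqnarray*}
\end{lemma}

\begin{proof}
By Arveson's extension theorem, the $*$-homomorphism $C^*_\pi(G) \to \Cred(G)$ extends to a u.c.p.\ map $\BB(\HH) \to \BB(\ell_2 G)$.
Compose it with the compressions to the subspaces $\ell_2 V_n$.
We obtain a u.c.p.\ map $\Psi \colon \BB(\HH) \to B$ such that
\begin{eqnarray*}
\Psi(\pi(g)) = \left( Q_n \lambda(g) |_{\ell_2 V_n} \right)_n, \qquad g \in G,
\end{eqnarray*}
where $Q_n$ is the projection from $\ell_2 G$ onto $\ell_2 V_n$.
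Define a u.c.p.\ map $\Phi \colon \BB(\HH) \to M$ by
\begin{eqnarray*}
\Phi(a) = \alpha \left( E_N ([\Psi(a)]) \right).
\end{eqnarray*}

For $b \in B$, let $b^{\mathrm{T}}$ be the componentwise transpose with respect to the bases $\{\delta_x\}$.
Right multiplication by $[b^{\mathrm{T}}]$ defines a $*$-representation of $B$ on $L^2(M, \tau)$.
It commutes with the left action of $M$.
Hence $a \otimes b \mapsto \tau(a [b^{\mathrm{T}}])$ is a state on $M \otimes_{\max} B$.
Composing it with $\Phi \otimes \mathrm{id}$, we get a state $\theta$ on $\BB(\HH) \otimes_{\max} B$ such that
\begin{eqnarray*}
\theta(a \otimes b) = \tau \left( \Phi(a) [b^{\mathrm{T}}] \right).
\end{eqnarray*}

Since $w_s$ is real, we have $[w_s^{\mathrm{T}}] = [w_s^*] = \alpha([v_s^*])$.
The maps $\alpha$ and $E_N$ preserve $\tau$, and $[v_s^*]$ belongs to $N$.
Therefore
\begin{eqnarray*}
\theta(\pi(s) \otimes w_s)
&=& \tau \circ \alpha \left( E_N([\Psi(\pi(s))]) \, [v_s^*] \right) \\
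&=& \tau \left( \Psi(\pi(s)) \, v_s^* \right) \\
&=& \lim_\omega \frac{\sharp \left( \{ y \in V_n \ |\ \{y, s^{-1} y\} \in \Ed_n \} \right)}{\sharp(V_n)}.
\end{eqnarray*}
When we sum over $s \in S$, each edge is counted once from each of its two ends.
\end{proof}

\begin{proposition}\label{PropositionLowerBound}
Let $E \subseteq \BB(\HH)$ be a finite dimensional subspace containing $\pi(S)$.
Then
\begin{eqnarray*}
\liminf_{n \to \infty} \frac{2 \, \sharp(\Ed_n)}{\sharp(V_n)} \le d_f(E) \, \sup_n \|A_{\chi_n}\|.
\end{eqnarray*}
\end{proposition}

\begin{proof}
By Lemma \ref{LemmaMax}, the left hand side is at most the norm of $z$ in $\BB(\HH) \otimes_{\max} B$.
Since $z \in E \otimes B$, Lemmas \ref{LemmaTensor} and \ref{LemmaMin} bound this norm by the right hand side.
\end{proof}

\section{Proof of the main theorem}\label{SectionProof}

We first prove a quantitative statement.

\begin{theorem}\label{TheoremGrowth}
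Let $G_0$ be a finitely generated non-exact subgroup of a group $G$, equipped with a word length.
There exists a constant $a > 1$ with the following property.
Let $\pi$ be a unitary representation of $G$ which weakly contains the regular representation, and let $E_\pi(m)$ be the linear span of the image under $\pi$ of the ball of radius $m$ in $G_0$.
Then
\begin{eqnarray*}
d_f(E_\pi(m)) \ge \frac{a^m}{46}, \qquad m \ge 1.
\end{eqnarray*}
\end{theorem}

\begin{proof}
Let $\rho$ be the constant of Section \ref{SectionGraph} for the group $G_0$.
Put $a = \rho^{-1/2}$ and $d = 1 / (2 \rho^m) = a^{2m} / 2$.
If $d < 2$, then $a^m < 2$, and the claim follows from $d_f \ge 1$.

Suppose that $d \ge 2$.
Proposition \ref{PropositionGraphs} gives signed $S(m)$-graphs in $G_0$ whose girth tends to infinity.
They are also $S(m)$-graphs in $G$, and $E_\pi(m)$ contains $\pi(S(m))$.
By Proposition \ref{PropositionLowerBound}, we have $d / 4 \le 8 \sqrt{d} \; d_f(E_\pi(m))$.
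Consequently,
\begin{eqnarray*}
d_f(E_\pi(m)) \ge \frac{\sqrt{d}}{32} = \frac{a^m}{32 \sqrt{2}} \ge \frac{a^m}{46}.
\end{eqnarray*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{TheoremIntro}]
If $G$ is exact, then $\ell_\infty G \rtimes_{\mathrm{red}} G$ is nuclear \cite[Theorem 5.1.6]{BO}.
This algebra has the LLP and contains $\Cred(G)$.
Thus (\ref{CondExact}) implies (\ref{CondEmbed}).
By Lemma \ref{LemmaSubalgebra}, (\ref{CondEmbed}) implies (\ref{CondOne}).
Taking $\pi = \lambda$, we see that (\ref{CondOne}) implies (\ref{CondFinite}).

Suppose that $G$ is not exact.
The reduced C$^*$-algebras of the finitely generated subgroups form a directed family with dense union in $\Cred(G)$.
Exactness passes to the closure of such a union.
Hence some finitely generated subgroup $G_0$ is not exact.
By Theorem \ref{TheoremGrowth}, we have $d_f(C^*_\pi(G)) = \infty$ for every representation $\pi$ which weakly contains $\lambda$.
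Thus (\ref{CondFinite}) implies (\ref{CondExact}).
\end{proof}

\section{Problems related to full C$^*$-algebra and crossed product}\label{SectionProblem}

The obstruction of Theorem \ref{TheoremIntro} cannot be removed by adding coefficients to the group algebra.

\begin{proposition}\label{PropositionCrossed}
A group $G$ is exact if and only if there exist an action of $G$ on a non-zero unital C$^*$-algebra $A$ and a C$^*$-norm on the algebraic crossed product, not smaller than the reduced norm, whose completion embeds into a C$^*$-algebra with the LLP.
\end{proposition}

\begin{proof}
For an exact group, take the reduced crossed product of $A = \ell_\infty G$.
Conversely, let $C$ be such a completion.
Represent it faithfully and unitally, and let $\pi(g)$ be the canonical unitaries.
The quotient map $C \to A \rtimes_{\mathrm{red}} G$ sends $C^*_\pi(G)$ onto a copy of $\Cred(G)$, so $\pi$ weakly contains $\lambda$.
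By Lemma \ref{LemmaSubalgebra}, we have $d_f(C^*_\pi(G)) = 1$.
Theorem \ref{TheoremIntro} shows that $G$ is exact.
\end{proof}

The case $A = \mathbb{C}$ with the maximal norm is the first half of Corollary \ref{CorollaryIntro}.
It applies to the groups of \cite{OsajdaLabel} with the Haagerup property, and to the residually finite groups of \cite{OsajdaRF}.
For the group of Zhao and Dong \cite{ZD}, Theorem \ref{TheoremIntro} gives a locally reflexive C$^*$-algebra which is not locally embeddable into $C^*(F_\infty)$.

The second half of Corollary \ref{CorollaryIntro} follows from the next proposition and Lemma \ref{LemmaSubalgebra}.
Passing to a hyperbolic group through a Rips construction with a Kazhdan kernel is a known device in the study of the LLP (cf.\ \cite{FFW}).

\begin{proposition}\label{PropositionHyperbolic}
There exists a hyperbolic group $G$ with $d_f(C^*(G)) = \infty$ and $d_f(\Cred(G)) = 1$.
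\end{proposition}

\begin{proof}
Let $Q$ be a finitely presented non-exact group (\cite{Gromov, Sapir}).
By the theorem of Ollivier and Wise \cite{OW}, there exist a hyperbolic group $G$ and a normal subgroup $H \subseteq G$ with property (T) such that $G / H \cong Q$.
Let $p \in C^*(H) \subseteq C^*(G)$ be the Kazhdan projection of $H$.
In every unitary representation of $G$, it acts as the projection onto the $H$-invariant vectors.
These vectors form a $G$-invariant subspace, so $p$ is central in $C^*(G)$.
The unital representations of $p \, C^*(G)$ are the unitary representations of $G$ which are trivial on $H$.
Hence the subalgebra $p \, C^*(G)$ is isomorphic to $C^*(Q)$.
By Theorem \ref{TheoremIntro},
\begin{eqnarray*}
d_f(C^*(G)) \ge d_f(C^*(Q)) = \infty.
\end{eqnarray*}
Since hyperbolic groups are exact \cite[Section 5.3]{BO}, we have $d_f(\Cred(G)) = 1$.
\end{proof}

Two questions are not answered by our argument.
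The group in Proposition \ref{PropositionHyperbolic} inherits the obstruction from a non-exact quotient.
The algebra $C^*(\mathrm{SL}_3(\mathbb{Z}))$ does not have the LLP by \cite{ISW}, but every quotient of this group is exact.

\begin{problem}
Is $C^*(\mathrm{SL}_3(\mathbb{Z}))$ locally embeddable into $C^*(F_\infty)$?
\end{problem}

The graphs of Section \ref{SectionGraph} can be constructed in any connected graph of bounded degree without property A.
Lemma \ref{LemmaMin}, however, uses the group structure.

\begin{problem}
Let $X$ be a uniformly locally finite metric space whose uniform Roe algebra is locally embeddable into $C^*(F_\infty)$.
Must $X$ have property A?
\end{problem}

\end{document}
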